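\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[breaklinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\gain}{\operatorname{gain}}
\allowdisplaybreaks

\title{Spin glass free energies below the glass transition:\\ linear time estimation and its limits}
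\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of the free energy $F_N$ of a given instance of the Ising mixed $p$-spin model with a non-zero external field. This quantity varies between instances on the scale $\sqrt N$. The known counting algorithms for spin glasses stop at or before the glass transition. We give a deterministic linear time algorithm which computes $F_N-\E F_N$ up to an error $\varepsilon\sqrt N$, for every mixture and at every temperature, including zero. In particular, it determines with probability at least $1-\varepsilon$ which of two independent instances has the larger ground state energy. This holds even in models where message passing cannot find an approximate ground state. The algorithm evaluates a TAP free energy at a message passing iterate. We show that the Gibbs measure concentrates on a band around this iterate, and that no stable algorithm gives better estimates of the Gibbs correlation functions. The proofs combine Gaussian conditioning, Guerra's interpolation and a convexity bound on the variance.
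\end{abstract}

\section{Introduction}
Approximating a partition function is a basic task in statistical physics, Bayesian inference and counting complexity. Mean-field spin glasses are the standard random instances of this task. Their limiting free energy is known at all temperatures~\cite{Tal06,Pan14,AC17}, but the limit does not distinguish one instance from another.

Algorithms that evaluate the free energy of a given instance are recent~\cite{BHLLR,HLMM,SZ,Wu}. They are very accurate, and they all work in the replica symmetric phase. In this article we ask what can be computed when replica symmetry is broken. We consider two targets: the free energy, and the correlation functions of the Gibbs measure.

Formally, let $\Sigma_N=\{\pm1\}^N$ and $R(x,y)=x\cdot y/N$. Fix a mixture $\xi(s)=\sum_{p=2}^dc_p^2s^p$. An instance is an array $G=(g_{i_1\dots i_p})$ of i.i.d.\ standard Gaussians, and its Hamiltonian is
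\begin{equation}\label{eq:H}
H(x)=\sum_{p=2}^d\frac{c_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^Ng_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad x\in\RR^N .
\end{equation}
Thus $\E H(x)H(y)=N\xi(R(x,y))$. The Sherrington--Kirkpatrick (SK) model is the case $d=2$. The free energy at inverse temperature $\beta$ and field $h$ is
\begin{equation}\label{eq:F}
F_N=\frac1\beta\log\sum_{\sigma\in\Sigma_N}\exp\big(\beta(H(\sigma)+h\one\cdot\sigma)\big).
\end{equation}
For $\beta=\infty$ we read \eqref{eq:F} as the ground state energy $\max_\sigma(H(\sigma)+h\one\cdot\sigma)$. We write $\langle\cdot\rangle$ for the Gibbs average. At $\beta=\infty$ it is the uniform average over the maximizers. The following is our only assumption.

\begin{ass}\label{ass}
The mixture $\xi\not\equiv0$, the field $h\neq0$ and $\beta\in(0,\infty]$ do not depend on $N$.
\end{ass}

The variance of $F_N$ is of order $N$. An estimate that ignores the input therefore has error of order $\sqrt N$ at best, and the error $o(N)$ achieved by optimization algorithms~\cite{Mon,AMS21,Sel} is too coarse to compete with it. The part of $F_N$ that depends on the instance is $F_N-\E F_N$. At low temperature it is the sum of contributions from configurations that, in many models, no known efficient algorithm can find. The counting results above leave the following question open:
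\begin{center}
\emph{Can a polynomial time algorithm resolve the instance-to-instance fluctuations\\ of the free energy below the glass transition?}
\end{center}

\noindent\textbf{Our contributions:} We answer this question affirmatively under Assumption~\ref{ass}. We impose no condition on the parity of $\xi$ or on the type of replica symmetry breaking.
\begin{itemize}
\item[(i)] \textbf{Free energy estimation:} With $k$ evaluations of $\nabla H$, we estimate $F_N-\E F_N$ with asymptotic mean squared error $O(k^{-3})N$ (Theorem~\ref{thm:main}). We identify the constant in this error exactly. As a consequence, two independent instances can be ranked by free energy or by ground state energy with error probability $O(1/k)$ (Corollary~\ref{cor:compare}).
\item[(ii)] \textbf{The root of the Gibbs measure:} Let $q_*$ be the smallest point in the support of the Parisi measure. Our iterates $m^k$ satisfy $R(m^k,m^k)=q_k\uparrow q_*$. We prove that a Gibbs sample, or the ground state, satisfies $R(\sigma,m^k)\to q_k$ (Theorem~\ref{thm:root}). This gives a precise meaning to the heuristic in~\cite{Sel} that message passing locates the root of the ultrametric tree.
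\item[(iii)] \textbf{Optimality:} As $k\to\infty$, the tensor $(m^k)^{\otimes r}$ is an optimal estimate of $\langle\sigma^{\otimes r}\rangle$ among all stable algorithms, a class which includes polynomials of bounded degree (Theorem~\ref{thm:barrier}).
\end{itemize}
Our guarantee is weaker than a relative approximation of the partition function. Also, the algorithm does not compute the number $\E F_N$, which is the same for all instances of size $N$; see Remark~\ref{rem:centering}.

\medskip
\noindent\textbf{Prior work:} Gamarnik and K{\i}z{\i}lda\u{g}~\cite{GK} proved that exact evaluation of the SK partition function is hard on average. Bencs, Huang, Lee, Liu and Regts~\cite{BHLLR} gave a quasi-polynomial time relative approximation at zero field in the second moment regime. Harbuzova, Lepsveridze, Majid and Moitra~\cite{HLMM} reduced the running time to a polynomial. Schmidhuber and Zlokapa~\cite{SZ} reached the static glass transition at zero field, and Wu~\cite{Wu} allowed fields of size $O(N^{-1/4})$ in the second moment regime. We are not aware of an earlier algorithm that resolves the fluctuations of $F_N$ when replica symmetry is broken.

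The law of these fluctuations is known for even mixtures. Chen, Dey and Panchenko~\cite{CDP} proved a central limit theorem at positive temperature, and Chen, Handschy and Lerman~\cite{CHL} treated the ground state. Both works use disorder chaos~\cite{Cha,Che13}, and neither gives a way to compute $F_N-\E F_N$ from $G$. Our formula for the limiting variance agrees with theirs. Our argument runs in the opposite order, and obtains chaos from the algorithm.

Our iteration is a form of Approximate Message Passing (AMP), which goes back in this setting to Bolthausen~\cite{Bol14}. Sellke~\cite{Sel} used the Parisi PDE at $q_*$ as the non-linearity in the first phase of his optimization algorithm. We use an incremental form of this idea, with orthogonal steps as in~\cite{Sub,Mon,AMS21}. Our estimator is modeled on the generalized TAP free energy of Chen, Panchenko and Subag~\cite{CPS}. Conditioning on successive gradients was used in~\cite{Bol19,BY,Bel} to bound the free energy at high temperature.

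Two earlier works compare AMP with the Gibbs measure itself. Chen and Tang~\cite{CT} showed that Bolthausen's iteration converges to the SK magnetizations when the overlap concentrates. Bhattacharya and Sen~\cite{BS} showed that, in the SK model at any temperature, AMP reproduces the Gibbs averages of linear statistics whose coefficients are independent of the couplings. They do so by differentiating the Parisi formula in the field and using a martingale property of the Parisi PDE. We use the same two ingredients for statistics whose coefficients depend on the couplings. The Parisi formula does not apply to such fields, and we replace it by a conditional form of Guerra's bound~\cite{Gue}. Finally, the use of chaos against stable algorithms follows~\cite{AMS22}.

\medskip
\noindent\textbf{Notation:} We set $\|x\|_N^2=R(x,x)$, and $\|T\|_N^2=N^{-r}\sum T_{i_1\dots i_r}^2$ for a tensor of order $r$. Scalar functions act on vectors coordinatewise. The letter $Z$ denotes a standard Gaussian, and $\theta(s)=s\xi'(s)-\xi(s)$. Constants may depend on $(\xi,h,\beta)$. The notation $O(\cdot)$, $o(\cdot)$ in $N$ may also depend on the number of iterations $k$. The arrow $\to$ between random variables means convergence in probability as $N\to\infty$.

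\medskip
\noindent\textbf{Structure:} Section~\ref{sec:results} presents the algorithm and the theorems. Section~\ref{sec:discussion} lists open questions, and Section~\ref{sec:proofs} contains the proofs. The Appendix proves the auxiliary lemmas.

\section{Our results}\label{sec:results}

We first recall the Parisi formula, in a normalization that covers all $\beta\in(0,\infty]$. Let $\cU_\beta$ be the set of integrable, non-decreasing, right-continuous functions $\zeta:[0,1)\to[0,\infty)$ with $\zeta\le\beta$. For $\zeta\in\cU_\beta$, let $\Phi_\zeta$ solve
\begin{equation}\label{eq:pde}
\partial_s\Phi_\zeta+\frac{\xi''(s)}2\big(\partial_{xx}\Phi_\zeta+\zeta(s)(\partial_x\Phi_\zeta)^2\big)=0,\qquad \Phi_\zeta(1,x)=\frac1\beta\log(2\cosh\beta x),
\end{equation}
with terminal condition $|x|$ if $\beta=\infty$. Define
\[
\cP(\zeta)=\Phi_\zeta(0,h)-\frac12\int_0^1s\xi''(s)\zeta(s)\,ds .
\]
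The next lemma collects known facts. Part (i) is from~\cite{Tal06,Pan14,AC15,AC17,CHL}; see also~\cite[Theorem 1]{Sel}. Parts (ii) and (iii) concern the PDE alone. They are in~\cite{AC15,JT16,Che17} for $\beta<\infty$ and in~\cite{CHL,AMS21,Sel} for $\beta=\infty$.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(i)] $\cP$ has a unique minimizer $\zeta_*\in\cU_\beta$. The ratio $F_N/N$ converges to $\cP_*:=\cP(\zeta_*)$ in probability and in mean.
\item[(ii)] $\Phi_\zeta(s,\cdot)$ is even, convex and $1$-Lipschitz. For $s<1$ it is smooth and strictly convex. Moreover $\|\Phi_\zeta-\Phi_{\zeta'}\|_\infty\le C\int_0^1|\zeta-\zeta'|$.
\item[(iii)] Write $\Phi=\Phi_{\zeta_*}$. Let $X_0=h$ and $dX_s=\xi''(s)\zeta_*(s)\partial_x\Phi(s,X_s)\,ds+\sqrt{\xi''(s)}\,dB_s$. Then $\Gamma(s):=\E[\partial_x\Phi(s,X_s)^2]$ is continuous on $[0,1)$, and for every $\zeta\in\cU_\beta$,
\begin{equation}\label{eq:variation}
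\frac{d}{d\varepsilon}\cP\big(\zeta_*+\varepsilon(\zeta-\zeta_*)\big)\Big|_{\varepsilon=0+}=\frac12\int_0^1\xi''(s)\big(\zeta(s)-\zeta_*(s)\big)\big(\Gamma(s)-s\big)\,ds .
\end{equation}
\end{itemize}
\end{lemma}

Let $q_*=\inf\{s:\zeta_*(s)>0\}$, with $q_*=1$ if $\zeta_*\equiv0$, and let $\tau_*=\xi'(q_*)$. For $0\le\tau\le\tau_*$ define
\begin{equation}\label{eq:psi}
\Psi(\tau,x)=\E\,\Phi\big(q_*,x+\sqrt{\tau_*-\tau}\,Z\big),\qquad u=\partial_x\Psi,\qquad \varphi(\tau)=\E\,u(\tau,h+\sqrt\tau Z)^2 .
\end{equation}
We have $|u|\le1$, and Gaussian integration by parts gives
\begin{equation}\label{eq:lip}
|\partial_xu(\tau,x)|\le(\tau_*-\tau)^{-1/2}\qquad\text{for }\tau<\tau_* .
\end{equation}
The scale of the fluctuations of $F_N$ will be given by
\begin{equation}\label{eq:v}
v=\int_0^{q_*}\xi''(s)\big(\Gamma(s)-s\big)\,ds .
\end{equation}
The following consequences of Lemma~\ref{lem:known} are proved in the Appendix. Part (ii) is closely related to~\cite[Lemma 3.4]{Sel}.

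\begin{lemma}\label{lem:phi}
\begin{itemize}
\item[(i)] $q_*>0$. For $s<q_*$ we have $\Phi(s,\cdot)=\Psi(\xi'(s),\cdot)$ and $\Gamma(s)=\varphi(\xi'(s))$. On $[0,\tau_*]$, $\varphi$ is a convergent power series with non-negative coefficients. It is not affine, and $\varphi(0)>0$.
\item[(ii)] $\varphi(\tau_*)=q_*$, and $\Gamma(s)>s$ for $s<q_*$. In particular $v>0$.
\item[(iii)] Let $\zeta_\omega=\zeta_*+\omega(1-\zeta_*/\beta)$, with $1/\infty=0$. Then $\cP(\zeta_\omega)=\cP_*+\omega v/2+o(\omega)$ as $\omega\downarrow0$.
\end{itemize}
\end{lemma}

\subsection{Estimation of the free energy}

Define a schedule by
\begin{equation}\label{eq:schedule}
q_0=0,\qquad \tau_a=\xi'(q_a),\qquad q_{a+1}=\varphi(\tau_a).
\end{equation}
By Lemma~\ref{lem:phi}, $q_a$ increases strictly to $q_*$. Algorithm~\ref{alg} takes steps whose lengths are prescribed by this schedule. An orthogonal projection plays the role of the usual Onsager correction.

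\begin{algorithm}[ht]
\begin{flushleft}
\textbf{Input:} The Hamiltonian $H$ and an integer $1\le k<N-1$.

\textbf{Output:} A vector $m^k$ and a number $\widehat F_k$.

\textbf{Steps:}
\begin{enumerate}
\item Set $x^0=h\one$, $m^0=0$ and $\Pi_0=I$.
\item For $a=1,\dots,k$, compute
\begin{align*}
w^a&=u(\tau_{a-1},x^{a-1}), & e^a&=\Pi_{a-1}w^a/\|\Pi_{a-1}w^a\|_N,\\
m^a&=m^{a-1}+\sqrt{q_a-q_{a-1}}\;e^a, & \Pi_a&=\Pi_{a-1}-e^a(e^a)^\top/N,\\
z^a&=\Pi_a\big(\nabla H(m^a)-\nabla H(m^{a-1})\big), & x^a&=x^{a-1}+z^a .
\end{align*}
If $\Pi_{a-1}w^a=0$, replace it by the first non-zero column of $\Pi_{a-1}$.
\item Return $m^k$ and
\begin{equation}\label{eq:estimator}
\widehat F_k=H(m^k)+h\one\cdot m^k+\sum_{i=1}^N\big(\Psi(\tau_k,x_i^k)-x_i^km_i^k\big)-\frac N2\int_0^1s\xi''(s)\zeta_*(s)\,ds .
\end{equation}
\end{enumerate}
\end{flushleft}
\caption{Free energy estimation}\label{alg}
\end{algorithm}

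\begin{theorem}\label{thm:main}
Suppose Assumption~\ref{ass} holds. Then $\Var(F_N)/N$ converges to $v>0$. For every fixed $k\ge1$ we have $\E\widehat F_k=N\cP_*+O(1)$, and
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1N\E\Big[\big((F_N-\E F_N)-(\widehat F_k-N\cP_*)\big)^2\Big]=\int_{q_k}^{q_*}\xi''(s)\big(\Gamma(s)-s\big)\,ds\le\frac C{k^3},
\end{equation}
where $C$ does not depend on $k$.
\end{theorem}

The centering constants cancel when two instances are compared.

\begin{corollary}\label{cor:compare}
Let $(F_N,\widehat F_k)$ and $(F_N',\widehat F_k')$ be computed from two independent instances. Then
\[
\limsup_{N\to\infty}\PP\big(\operatorname{sign}(\widehat F_k-\widehat F_k')\ne\operatorname{sign}(F_N-F_N')\big)\le\frac Ck .
\]
\end{corollary}

\begin{remark}[Running time]
As in~\cite{Mon,AMS21,Sel}, we count real arithmetic operations. We treat the finitely many scalar functions $\Psi(\tau_a,\cdot)$, $u(\tau_a,\cdot)$ and the constants in Algorithm~\ref{alg} as available at unit cost. They depend on $(\xi,h,\beta,k)$ only. The running time is $O(kN^d+k^2N)$, which is linear in the size of the input. Root mean squared error $\varepsilon\sqrt N$ requires $k=O(\varepsilon^{-2/3})$.
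\end{remark}

\begin{remark}[Centering]\label{rem:centering}
Let $b_N=\E F_N-N\cP_*$ be the finite-size correction to the Parisi formula. Theorem~\ref{thm:main} says that $\widehat F_k+b_N$ estimates $F_N$ itself. We do not prove that $b_N=o(\sqrt N)$. An absolute estimate of $F_N$ therefore uses one number that does not depend on the instance, such as the $O(\log N)$ bits of $\lfloor b_N\rfloor$. The estimate of $F_N-\E F_N$ and Corollary~\ref{cor:compare} use no such advice.
\end{remark}

\begin{remark}[Polynomial approximation]
The bound $\E\|\nabla_GF_N\|^2\le N\xi(1)$ shows that $F_N$ is within $\varepsilon\sqrt N$ in $L^2$ of its Hermite truncation of degree $O(\varepsilon^{-2})$. This does not by itself give an algorithm, since the Hermite coefficients are averages over the low temperature Gibbs measure.
\end{remark}

\begin{remark}[Search and estimation]
For even mixtures with an overlap gap, AMP and other Lipschitz algorithms output configurations whose energy is below the maximum by order $N$~\cite{Sel,HS}. Theorem~\ref{thm:main} applies to these models whenever $h\ne0$. There, AMP cannot find an approximate ground state, but it determines the fluctuation of the ground state energy to leading order.
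\end{remark}

\subsection{Estimation of correlation functions}

We next describe the vector $m^k$. For an estimator $A=A_N(G)\in(\RR^N)^{\otimes r}$ of the $r$-point correlation function, define
\[
\gain(A)=\E\big\|\langle\sigma^{\otimes r}\rangle\big\|_N^2-\E\big\|\langle\sigma^{\otimes r}\rangle-A\big\|_N^2 .
\]
This is the improvement in mean squared error over the estimator $0$.

\begin{theorem}\label{thm:root}
Suppose Assumption~\ref{ass} holds. For all $k\ge1$ and $\eta>0$ there is $c>0$ such that, with probability tending to one,
\[
\big\langle\one\{|R(\sigma,m^k)-q_k|>\eta\}\big\rangle\le e^{-cN}.
\]
For $\beta=\infty$ the left side is zero with probability tending to one. Moreover, $\gain((m^k)^{\otimes r})$ converges to $q_k^r$ for every $r\ge1$.
\end{theorem}

Since $\|m^k\|_N^2=q_k$, the theorem says that $\sigma-m^k$ is nearly orthogonal to $m^k$ for a Gibbs sample $\sigma$. At $\beta=\infty$, the cosine of the angle between $m^k$ and the ground state tends to $\sqrt{q_k}$.

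\subsection{A matching barrier for stable algorithms}

For $t\in[0,1]$ let $G^t=tG+\sqrt{1-t^2}\,G'$, where $G'$ is an independent copy of $G$.

\begin{definition}[Stable estimator]
A sequence of square integrable estimators $A_N$ is stable if
\[
\lim_{t\uparrow1}\limsup_{N\to\infty}\E\big\|A_N(G)-A_N(G^t)\big\|_N^2=0 .
\]
\end{definition}

For a polynomial $A$ of degree $D$, the expectation above is at most $2(1-t^D)\E\|A\|_N^2$. Hence polynomials of bounded degree and bounded second moment are stable.

\begin{theorem}\label{thm:barrier}
Suppose Assumption~\ref{ass} holds and fix $r\ge1$. Every stable estimator satisfies $\limsup_N\gain(A_N)\le q_*^r$. Each $(m^k)^{\otimes r}$ is stable. Consequently, the supremum of the asymptotic gain over stable estimators is exactly $q_*^r$.
\end{theorem}

\begin{remark}
Let $\beta<\infty$, and let $\mu$ be the Parisi measure, whose distribution function is $\zeta_*/\beta$. If $c_p\ne0$, then $\E\|\langle\sigma^{\otimes p}\rangle\|_N^2$ converges to $\int q^p\,d\mu$~\cite[Section 3.7]{Pan13}. The optimal error of stable estimators of $\langle\sigma^{\otimes p}\rangle$ is therefore $\int q^p\,d\mu-q_*^p$. It is positive exactly when replica symmetry is broken. In that phase, stable algorithms miss a constant fraction of the correlation functions, while they miss an arbitrarily small fraction of the variance of $F_N$.
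\end{remark}

\section{Discussion and future directions}\label{sec:discussion}
Several questions remain open.
\begin{enumerate}
\item[(i)] Finite-size corrections: A bound $b_N=o(\sqrt N)$ would make $\widehat F_k$ an absolute estimate of $F_N$. Our proof uses only $b_N=o(N)$ and gives no information on the rate.
\item[(ii)] Finer accuracy: We keep $k$ fixed as $N\to\infty$. An error $N^{1/2-c}$ may be attainable with polynomially many iterations, but the constants in Lemma~\ref{lem:key} deteriorate too quickly in $k$ to show this. The best accuracy achievable in polynomial time is unknown to us.
\item[(iii)] Zero field: For $h=0$ the fluctuations are smaller. In the low temperature SK model they have order $N^{1/6+o(1)}$~\cite{OAI}. Our iteration needs $\varphi(0)>0$ and does not address that scale.
\item[(iv)] Other disorder: The estimator \eqref{eq:estimator} makes sense for non-Gaussian couplings, but our analysis relies on Gaussian conditioning.
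\item[(v)] Unstable algorithms: Theorem~\ref{thm:barrier} does not cover all polynomial time algorithms. It would be interesting to obtain the same barrier from a standard average-case hardness assumption.
\end{enumerate}

\section{Proofs}\label{sec:proofs}
Section~\ref{sec:mainproof} develops the common tools and proves Theorem~\ref{thm:main}. Corollary~\ref{cor:compare}, Theorem~\ref{thm:root} and Theorem~\ref{thm:barrier} are proved in Sections~\ref{sec:compareproof}, \ref{sec:rootproof} and~\ref{sec:barrierproof}.

For $S\subseteq\Sigma_N$ and a function $E$ on $S$, let $\sF(S;E)=\beta^{-1}\log\sum_{\sigma\in S}e^{\beta E(\sigma)}$. This is a maximum when $\beta=\infty$, and it is $-\infty$ when $S$ is empty. We abbreviate $\sF(S)=\sF(S;H(\sigma)+h\one\cdot\sigma)$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

We will show that $\Var(\widehat F_k)$ and $\Cov(F_N,\widehat F_k)$ have the same leading term, and that this term nearly matches an upper bound on $\Var(F_N)$.

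For use in Section~\ref{sec:barrierproof}, we allow the algorithm to see only part of the disorder. Fix $t\in(0,1]$ and write $H=H^0+H^1$, where $H^0,H^1$ are independent Hamiltonians with mixtures $t\xi$ and $(1-t)\xi$. Run Step 2 of Algorithm~\ref{alg} on $H^0$, with the schedule
\begin{equation}\label{eq:tschedule}
q_0=0,\qquad\tau_a=t\xi'(q_a),\qquad q_{a+1}=\varphi(\tau_a).
\end{equation}
The $q_a$ still increase strictly, and $q_a<q_*$. The free energy and the Gibbs measure always refer to $H$. The case $t=1$ is Algorithm~\ref{alg}.

Let $\cF_a=\sigma(z^1,\dots,z^a)$. The objects $w^{a+1}$, $m^{a+1}$ and $\Pi_{a+1}$ are $\cF_a$-measurable. By construction,
\begin{equation}\label{eq:gram}
R(m^a,m^b)=q_{\min(a,b)},\qquad \Pi_am^b=m^b-m^a\quad\text{for }a\le b .
\end{equation}
Set $\Delta_a=\tau_a-\tau_{a-1}$ and
\[
\gamma_a(x)=\frac{\xi'(R(x,m^a))-\xi'(R(x,m^{a-1}))}{\xi'(q_a)-\xi'(q_{a-1})},\qquad K_k(x)=H(x)-\sum_{a=1}^k\gamma_a(x)\,z^a\cdot x .
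\]
By \eqref{eq:gram}, $\gamma_a(m^b)=1$ for $b\ge a$, and $\gamma_a(m^{a-1})=0$.

\begin{lemma}\label{lem:cond}
Given $\cF_{a-1}$, the vector $z^a$ and the process $K_a$ are independent and centered Gaussian. The covariance of $z^a$ is $\Delta_a\Pi_a$, and that of $K_a$ is
\begin{equation}\label{eq:cov}
C_a(x,x')=N\xi(R(x,x'))-\sum_{b=1}^a\Delta_b\,\gamma_b(x)\gamma_b(x')\;x\cdot\Pi_bx' .
\end{equation}
\end{lemma}

\begin{proof}
The process $H^1$ is independent of $H^0$. So it suffices to prove the claim for $K_a^0=K_a-H^1$, with covariance $C_a^0$ obtained by replacing $\xi$ with $t\xi$ in the first term of \eqref{eq:cov}. We use induction on $a$. Condition on $\cF_{a-1}$, so that $K_{a-1}^0$ is centered Gaussian with covariance $C_{a-1}^0$.

For $y$ in the range of $\Pi_a$, define the linear functional
\[
L_yf=y\cdot\big(\nabla f(m^a)-\nabla f(m^{a-1})\big).
\]
Then $y\cdot z^a=L_yH^0$. For $b\le a$, the gradient of $\gamma_b$ lies in the span of $m^b$ and $m^{b-1}$, so it is orthogonal to $y$. Hence, for every vector $y'$,
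\begin{equation}\label{eq:kill}
L_y\big[\gamma_b(x)\,y'\cdot x\big]=\big(\gamma_b(m^a)-\gamma_b(m^{a-1})\big)\,y\cdot y'=\one\{b=a\}\,y\cdot y' .
\end{equation}
It follows that $y\cdot z^a=L_yK_{a-1}^0$. Thus $(z^a,K_{a-1}^0)$ is centered and jointly Gaussian.

Apply $L_y$ to the second argument of $C_{a-1}^0$. By \eqref{eq:kill} only the first term contributes, and we obtain
\[
\Cov\big(K_{a-1}^0(x),\,y\cdot z^a\big)=\Delta_a\gamma_a(x)\,y\cdot x .
\]
Now apply $L_{y'}$ in $x$, for $y'$ in the range of $\Pi_a$. By \eqref{eq:kill}, $\Cov(y'\cdot z^a,y\cdot z^a)=\Delta_a\,y\cdot y'$. The regression of $K_{a-1}^0(x)$ on $z^a$ is therefore $\gamma_a(x)z^a\cdot x$. The residual $K_a^0$ is independent of $z^a$ and has covariance $C_a^0$.
\end{proof}

Let $\tilde g$ be a standard Gaussian vector in $\RR^N$, independent of everything else. For $\rho\in[0,1]$ define
\begin{equation}\label{eq:yrho}
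y^a_\rho=u\big(\tau_a,\;x^{a-1}+\rho z^a+\sqrt{1-\rho^2}\sqrt{\Delta_a}\,\Pi_a\tilde g\big).
\end{equation}

\begin{lemma}\label{lem:se}
For all fixed $a\ge1$, $k\ge0$ and $\rho\in[0,1]$,
\begin{gather*}
\|z^a\|_N^2\to\Delta_a,\qquad \|m^a-w^a\|_N\to0,\qquad \frac1N\sum_{i=1}^N\Psi(\tau_k,x_i^k)\to\Phi(0,h),\\
R(w^{a+1},\Pi_ay^a_\rho)\to\varphi(\tau_{a-1}+\rho\Delta_a)-q_a .
\end{gather*}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cond}, on an enlarged probability space we may write $z^a=\sqrt{\Delta_a}\,\Pi_ag^a$. Here $g^a$ is standard Gaussian and independent of $g^1,\dots,g^{a-1}$, which determine $\Pi_a$. Since $I-\Pi_a$ has rank $a$, we have $\|z^a-\sqrt{\Delta_a}g^a\|_N\to0$.

The functions $u(\tau_a,\cdot)$ and $\Psi(\tau_a,\cdot)$ are Lipschitz. We may therefore replace $x^a$ by $h\one+\sum_{b\le a}\sqrt{\Delta_b}\,g^b$, and $\Pi_a\tilde g$ by $\tilde g$, in the empirical averages below. After this replacement the coordinates are i.i.d. The first and third claims follow from the law of large numbers and the identity $\E\Psi(\tau_k,h+\sqrt{\tau_k}Z)=\Psi(0,h)=\Phi(0,h)$.

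If $W$ is a Brownian motion, then $u(\tau,h+W_\tau)$ is a martingale with second moment $\varphi(\tau)$. Hence $R(w^a,w^b)\to q_{\min(a,b)}$. Suppose that $\|m^b-w^b\|_N\to0$ for all $b<a$. Then $w^a-m^{a-1}$ is asymptotically orthogonal to $m^1,\dots,m^{a-1}$, and so to $e^1,\dots,e^{a-1}$. This gives
\begin{equation}\label{eq:nondeg}
\|\Pi_{a-1}w^a-(w^a-m^{a-1})\|_N\to0,\qquad\|\Pi_{a-1}w^a\|_N^2\to q_a-q_{a-1}>0 .
\end{equation}
The second claim follows by induction.

By \eqref{eq:nondeg}, $R(w^{a+1},\Pi_ay_\rho^a)-R(w^{a+1}-w^a,y_\rho^a)\to0$. The Gaussian arguments of $w^{a+1}$ and $y_\rho^a$ share a component of variance $\tau_{a-1}+\rho\Delta_a$, and are otherwise independent. The martingale property gives $R(w^{a+1},y_\rho^a)\to\varphi(\tau_{a-1}+\rho\Delta_a)$ and $R(w^a,y_\rho^a)\to\varphi(\tau_{a-1})=q_a$.
\end{proof}

We need two versions of Guerra's bound~\cite{Gue}. For even mixtures at positive temperature, the second is due to Talagrand~\cite{Tal07}. We prove both in the Appendix.

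\begin{lemma}\label{lem:guerra}
\begin{itemize}
\item[(i)] Let $s_0\in[0,1)$, and let $\zeta\in\cU_\beta$ vanish on $[0,s_0)$. For every $\varepsilon>0$ there are $\delta>0$ and $N_0$ with the following property. Let $N\ge N_0$, $\emptyset\ne S\subseteq\Sigma_N$, $y\in\RR^N$ and $c\in\RR$. Let $K$ be a centered Gaussian process on $S$ such that
\[
\Big|\frac1N\E K(\sigma)K(\sigma')-\xi(R(\sigma,\sigma'))+\xi'(s_0)R(\sigma,\sigma')-c\Big|\le\delta\qquad\text{for all }\sigma,\sigma'\in S .
\]
Then
\[
\E\,\sF\big(S;K(\sigma)+y\cdot\sigma\big)\le\sum_{i=1}^N\Phi_\zeta(s_0,y_i)-\frac N2\int_0^1s\xi''(s)\zeta(s)\,ds+\varepsilon N .
\]
\item[(ii)] If $0<\omega<\beta$ and $\zeta\in\cU_\beta$ satisfies $\zeta\ge\omega$, then $\limsup_N(\omega N)^{-1}\log\E e^{\omega F_N}\le\cP(\zeta)$.
\end{itemize}
\end{lemma}

Call a sequence of random sets $S\subseteq\Sigma_N$ \emph{negligible} if there is $c>0$ such that $\sF(S)\le N(\cP_*-c)$ with probability tending to one. A finite union of negligible sets is negligible. By Lemma~\ref{lem:known}(i), with probability tending to one a negligible set has Gibbs mass at most $e^{-\beta cN/2}$, which is zero when $\beta=\infty$.

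The next lemma is the main step. It says that a Gibbs sample is indistinguishable from $w^{k+1}$ along any direction that the algorithm has computed after $k$ steps.

\begin{lemma}\label{lem:key}
Fix $k\ge0$ and $\eta>0$. Let $y\in\RR^N$ satisfy $\|y\|_N\le1$, and suppose it is a function of $z^1,\dots,z^k$ and of randomness independent of $(H^0,H^1)$. Then the sets
\[
\{\sigma:|R(\sigma-w^{k+1},y)|>\eta\}\qquad\text{and}\qquad\{\sigma:|R(\sigma,m^{k+1})-q_{k+1}|>\eta\}
\]
are negligible.
\end{lemma}

\begin{proof}
The second statement follows from the first with $y=m^{k+1}$, since $R(w^{k+1},m^{k+1})\to q_{k+1}$ by Lemma~\ref{lem:se}. We prove the first by induction on $k$. For $\delta>0$, let
\[
B_\delta=\{\sigma\in\Sigma_N:|R(\sigma,m^a)-q_a|\le\delta\text{ for all }1\le a\le k\}.
\]
By the induction hypothesis its complement is negligible. For $k=0$ the complement is empty. Replacing $y$ by $-y$ if necessary, it suffices to find $\delta>0$ such that
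\[
S=\{\sigma\in B_\delta:R(\sigma-w^{k+1},y)>\eta\}
\]
is negligible. Below, $C$ may depend on $k$ and $t$, but not on $\delta$ or $N$.

On $B_\delta$ we have $|\gamma_a(\sigma)-1|\le C\delta$ and $|R(\sigma,e^a)-\sqrt{q_a-q_{a-1}}|\le C\delta$ for $a\le k$. Hence
\[
|R(\sigma,\Pi_a\sigma')-R(\sigma,\sigma')+q_a|\le C\delta\qquad\text{for }\sigma,\sigma'\in B_\delta .
\]
Substituting in \eqref{eq:cov} gives
\begin{equation}\label{eq:bandcov}
\Big|\frac1NC_k(\sigma,\sigma')-\xi(R(\sigma,\sigma'))+\tau_kR(\sigma,\sigma')-\sum_{a=1}^k\Delta_aq_a\Big|\le C\delta .
\end{equation}
Also, the norms $\|z^a\|_N$ are bounded with probability tending to one. On that event,
\[
H(\sigma)+h\one\cdot\sigma\le K_k(\sigma)+x^k\cdot\sigma+C\delta N\qquad\text{on }B_\delta .
\]
For $\lambda>0$ and $\sigma\in S$ we have $\lambda(y\cdot\sigma-y\cdot w^{k+1}-\eta N)\ge0$. Therefore
\begin{equation}\label{eq:tilt}
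\sF(S)\le\sF\big(B_\delta;K_k(\sigma)+(x^k+\lambda y)\cdot\sigma\big)-\lambda\,y\cdot w^{k+1}-\lambda\eta N+C\delta N .
\end{equation}

Condition on $\cF_k$ and on the auxiliary randomness. We may assume $B_\delta\ne\emptyset$. Define $s_0<q_*$ by $\xi'(s_0)=\tau_k$, so that $\Phi(s_0,\cdot)=\Psi(\tau_k,\cdot)$. Given $\varepsilon>0$, \eqref{eq:bandcov} allows us to apply Lemma~\ref{lem:guerra}(i) with $\zeta=\zeta_*$ for all small $\delta$. Since $C_k(\sigma,\sigma)\le N\xi(1)$, the first term on the right of \eqref{eq:tilt} has conditional variance at most $N\xi(1)$, by the Gaussian Poincar\'e inequality. With probability tending to one it is thus at most
\[
\sum_{i=1}^N\Psi(\tau_k,x_i^k+\lambda y_i)-\frac N2\int_0^1s\xi''(s)\zeta_*(s)\,ds+2\varepsilon N .
\]
Let $L=(\tau_*-\tau_k)^{-1/2}$. By \eqref{eq:lip} and the definition $w^{k+1}=u(\tau_k,x^k)$,
\[
\sum_{i=1}^N\Psi(\tau_k,x_i^k+\lambda y_i)\le\sum_{i=1}^N\Psi(\tau_k,x_i^k)+\lambda\,y\cdot w^{k+1}+\frac{L\lambda^2N}2 .
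\]
The linear term cancels against the one in \eqref{eq:tilt}. By Lemma~\ref{lem:se}, with probability tending to one,
\[
\frac1N\sF(S)\le\cP_*-\lambda\eta+\frac{L\lambda^2}2+3\varepsilon+C\delta .
\]
Choose $\lambda=\eta/L$, then $\varepsilon$ small, and then $\delta$ small. The right side is then at most $\cP_*-\eta^2/(4L)$.
\end{proof}

We also need an upper bound on the variance. The inequality \eqref{eq:convex} below is a consequence of Chen's Gaussian convexity theorem~\cite{Che23}. We include a direct proof.

\begin{lemma}\label{lem:var}
$\limsup_N\Var(F_N)/N\le v$.
\end{lemma}

\begin{proof}
The free energy is a convex Lipschitz function $f$ of $G$. We claim that for $\omega>0$,
\begin{equation}\label{eq:convex}
\log\E e^{\omega f(G)}\ge\omega\,\E f(G)+\frac{\omega^2}2\Var f(G).
\end{equation}
Write $G=B_1$ for a Brownian motion $B$, and set $V_s=\E[\nabla f(B_1)\mid B_s]$. The Clark--Ocone formula gives $\Var f(G)=\int_0^1\E|V_s|^2ds$. Use the bounded adapted drift $\omega V_s$ in the Bou\'e--Dupuis formula~\cite{BD}, and then the convexity of $f$:
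\begin{align*}
\log\E e^{\omega f(G)}&\ge\omega\,\E f\Big(B_1+\omega\int_0^1V_s\,ds\Big)-\frac{\omega^2}2\int_0^1\E|V_s|^2ds\\
&\ge\omega\,\E f(G)+\omega^2\int_0^1\E[\nabla f(B_1)\cdot V_s]\,ds-\frac{\omega^2}2\int_0^1\E|V_s|^2ds .
\end{align*}
Since $\E[\nabla f(B_1)\cdot V_s]=\E|V_s|^2$, this is \eqref{eq:convex}.

For $\omega<\beta$, the function $\zeta_\omega$ of Lemma~\ref{lem:phi}(iii) lies in $\cU_\beta$ and is at least $\omega$. By \eqref{eq:convex}, Lemma~\ref{lem:guerra}(ii) and Lemma~\ref{lem:known}(i),
\[
\limsup_N\frac{\Var(F_N)}N\le\frac2\omega\big(\cP(\zeta_\omega)-\cP_*\big).
\]
Let $\omega\downarrow0$ and apply Lemma~\ref{lem:phi}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=1$.

\smallskip\noindent\textbf{(i) Martingale decomposition:} Since $\gamma_a(m^k)=1$ for $a\le k$, we have
\[
H(m^k)+h\one\cdot m^k-x^k\cdot m^k=K_k(m^k).
\]
Let $A_a=\sum_i\Psi(\tau_a,x_i^a)$, so that $A_0=N\Phi(0,h)$. Then
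\begin{equation}\label{eq:decomp}
\widehat F_k=N\cP_*+(A_k-A_0)+K_k(m^k).
\end{equation}
Set $Y_a=A_a-\E[A_a\mid\cF_{a-1}]$ for $a\le k$, and $Y_{k+1}=K_k(m^k)$. By Lemma~\ref{lem:cond} these are martingale differences. Let $Y$ be their sum.

Given $\cF_{a-1}$, the coordinate $z_i^a$ is Gaussian with variance $\Delta_a(\Pi_a)_{ii}$. On the other hand, $\Psi(\tau_{a-1},x)=\E\Psi(\tau_a,x+\sqrt{\Delta_a}Z)$. By \eqref{eq:lip},
\[
\big|\E[A_a\mid\cF_{a-1}]-A_{a-1}\big|\le\frac{\Delta_a}{2\sqrt{\tau_*-\tau_a}}\sum_{i=1}^N\big(1-(\Pi_a)_{ii}\big)=\frac{a\Delta_a}{2\sqrt{\tau_*-\tau_a}} .
\]
Thus $|\widehat F_k-N\cP_*-Y|$ is bounded by a constant independent of $N$. In particular, $\E\widehat F_k=N\cP_*+O(1)$.

\smallskip\noindent\textbf{(ii) Covariances:} We use the standard Gaussian covariance identity (see~\cite{Cha}). If $z,\tilde z$ are independent $\mathcal N(0,\Delta\Pi)$ vectors, with $\Pi$ a projection, and $f_1,f_2$ are Lipschitz on the range of $\Pi$, then
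\begin{equation}\label{eq:covid}
\Cov(f_1(z),f_2(z))=\Delta\int_0^1\E\Big[\nabla f_1(z)\cdot\Pi\,\nabla f_2\big(\rho z+\sqrt{1-\rho^2}\,\tilde z\big)\Big]d\rho .
\end{equation}
Fix $a\le k$, and condition on $\cF_{a-1}$ and on $K_a$. By Lemma~\ref{lem:cond}, $z^a$ still has law $\mathcal N(0,\Delta_a\Pi_a)$. As functions of $z^a$, the variables $F_N$ and $A_a$ have gradients $\langle\gamma_a(\sigma)\sigma\rangle$ and $w^{a+1}$, almost everywhere along the range of $\Pi_a$. With $y_\rho^a$ as in \eqref{eq:yrho}, the identity \eqref{eq:covid} gives
\begin{align*}
\E[Y_a^2]&=N\Delta_a\int_0^1\E\,R(w^{a+1},\Pi_ay_\rho^a)\,d\rho,\\
\E[F_NY_a]&=N\Delta_a\int_0^1\E\big\langle\gamma_a(\sigma)R(\sigma,\Pi_ay_\rho^a)\big\rangle\,d\rho .
\end{align*}
The integrands are bounded. By Lemma~\ref{lem:key}, under $\E\langle\cdot\rangle$ we have $\gamma_a(\sigma)\to1$ and $R(\sigma-w^{a+1},\Pi_ay_\rho^a)\to0$. By Lemma~\ref{lem:se}, both $\E[Y_a^2]/N$ and $\E[F_NY_a]/N$ therefore converge to
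\begin{equation}\label{eq:incr}
\int_{\tau_{a-1}}^{\tau_a}\varphi(\tau)\,d\tau-\Delta_aq_a .
\end{equation}

Given $\cF_k$, the variable $Y_{k+1}$ is Gaussian with variance $C_k(m^k,m^k)=N\kappa_k$. By \eqref{eq:gram} and \eqref{eq:cov},
\begin{equation}\label{eq:kappa}
\kappa_k=\xi(q_k)-\sum_{a=1}^k\Delta_a(q_k-q_a).
\end{equation}
Gaussian integration by parts, conditionally on $\cF_k$, gives
\[
\frac1N\E[F_NY_{k+1}]=\frac1N\E\langle C_k(\sigma,m^k)\rangle=\E\Big\langle\xi(R(\sigma,m^k))-\sum_{a=1}^k\Delta_a\gamma_a(\sigma)R(\sigma,m^k-m^a)\Big\rangle .
\]
This converges to $\kappa_k$ by Lemma~\ref{lem:key}. Adding \eqref{eq:incr} over $a$ to \eqref{eq:kappa}, we find that $\E[Y^2]/N$ and $\E[F_NY]/N$ both converge to
\[
v_k:=\int_0^{\tau_k}\varphi(\tau)\,d\tau-\theta(q_k)=\int_0^{q_k}\xi''(s)\big(\Gamma(s)-s\big)\,ds .
\]
Consequently,
\begin{equation}\label{eq:pyth}
0\le\E\big[(F_N-\E F_N-Y)^2\big]=\Var(F_N)-Nv_k+o(N).
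\end{equation}
Since $v_k\uparrow v$, this shows that $\liminf_N\Var(F_N)/N\ge v$. Lemma~\ref{lem:var} now gives $\Var(F_N)/N\to v$. Substituting in \eqref{eq:pyth} and using step (i) proves the equality in \eqref{eq:main}.

\smallskip\noindent\textbf{(iii) The rate in $k$:} Let $g(s)=\varphi(\xi'(s))-s$ on $[0,q_*]$. By Lemma~\ref{lem:phi}, $g$ is convex and non-negative, and it vanishes at $q_*$. So $g$ is decreasing. On $[q_1,q_*)$ we have $g''\ge c:=\varphi''(\tau_1)\xi''(q_1)^2>0$, and hence $g(s)\ge c(q_*-s)^2/2$ there.

Put $d_k=q_*-q_k$. Since $q_{k+1}-q_k=g(q_k)$, we get $d_{k+1}\le d_k-cd_k^2/2$, and so $d_k\le C/k$. The increments $g(q_k)$ decrease, so $g(q_{2k})\le d_k/k$. It follows that $g(q_k)\le C/k^2$. Finally,
\[
v-v_k\le\xi''(1)\,d_k\,g(q_k)\le Ck^{-3}.\qedhere
\]
\end{proof}

\subsection{Proof of Corollary~\ref{cor:compare}}\label{sec:compareproof}
By \eqref{eq:kappa} and the convexity of $\xi$ on $[0,1]$,
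\[
\kappa_{k+1}-\kappa_k=\xi(q_{k+1})-\xi(q_k)-\xi'(q_k)(q_{k+1}-q_k)\ge0 .
\]
Thus $\kappa_k\ge\kappa_1=\xi(q_1)>0$. By \eqref{eq:decomp}, given $\cF_k$ and the second instance, $\widehat F_k-\widehat F_k'$ is Gaussian with variance $N\kappa_k$. Hence
\[
\PP\big(|\widehat F_k-\widehat F_k'|\le\sqrt N/k\big)\le C/k .
\]
By Theorem~\ref{thm:main} and Chebyshev's inequality,
\[
\limsup_N\PP\big(|(F_N-F_N')-(\widehat F_k-\widehat F_k')|\ge\sqrt N/k\big)\le Ck^2\cdot k^{-3}.
\]
Outside these two events the signs agree. \qed

\subsection{Proof of Theorem~\ref{thm:root}}\label{sec:rootproof}
The concentration statement is Lemma~\ref{lem:key} with $t=1$. Since $\|m^k\|_N^2=q_k$, we have
\[
\gain((m^k)^{\otimes r})=2\,\E\langle R(\sigma,m^k)^r\rangle-q_k^r .
\]
This converges to $q_k^r$ by bounded convergence. \qed

\subsection{Proof of Theorem~\ref{thm:barrier}}\label{sec:barrierproof}
Let $R_t$ be the overlap of independent Gibbs samples from the instances $G$ and $G^t$. Let $q(t)\le q_*$ be the limit of the schedule \eqref{eq:tschedule}. For even mixtures, the following lemma is in~\cite{Che13,CHL}.

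\begin{lemma}\label{lem:chaos}
For every $t\in(0,1)$, $R_t\to q(t)$.
\end{lemma}

\begin{proof}
We first show that $q(\cdot)$ is continuous and that
\begin{equation}\label{eq:vint}
\int_0^1\xi(q(t))\,dt=v .
\end{equation}
Let $\chi(\tau)=\xi'(\varphi(\tau))$. By Lemma~\ref{lem:phi}, $\chi(\tau)-\tau$ is convex, positive on $[0,\tau_*)$ and zero at $\tau_*$. It is therefore strictly decreasing. Hence $T(\tau)=\tau/\chi(\tau)$ is a continuous increasing bijection from $[0,\tau_*]$ to $[0,1]$. The recursion $\tau_{a+1}=t\chi(\tau_a)$ converges to $T^{-1}(t)$. So $q(t)=\varphi(T^{-1}(t))$, which is continuous. Integrating by parts twice,
\[
\int_0^{\tau_*}\xi(\varphi(\tau))\,dT(\tau)=\xi(q_*)-\int_0^{\tau_*}\tau\,d\varphi(\tau)=\int_0^{\tau_*}\varphi(\tau)\,d\tau-\theta(q_*)=v .
\]
This proves \eqref{eq:vint}.

Set $f_N(t)=\E\,\xi(R_t)=N^{-1}\E[\nabla F_N(G)\cdot\nabla F_N(G^t)]$. The Hermite expansion of $\nabla F_N$ shows that $f_N$ is non-decreasing. By \eqref{eq:covid} and Theorem~\ref{thm:main}, $\int_0^1f_N=\Var(F_N)/N$ converges to $v$.

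Realize the two Hamiltonians as $H^0+H^1$ and $H^0+H^2$, where $H^2$ is an independent copy of $H^1$. Let $\sigma,\sigma'$ be the two samples, and let $m^k$ be computed from $H^0$. Put $\varrho_k=R(\sigma-m^k,\sigma'-m^k)$. Lemma~\ref{lem:key} applies to each of the two systems, and gives $R_t-q_k-\varrho_k\to0$.

Given $H^0$, the samples $\sigma,\sigma'$ are i.i.d. Hence, for all $j\ge1$,
\[
\E\varrho_k^j=\E\big\|\E[(\sigma-m^k)^{\otimes j}\mid H^0]\big\|_N^2\ge0 .
\]
All derivatives of $\xi$ at $q_k$ are non-negative. Expanding the polynomial $\xi$ around $q_k$, we obtain
\begin{equation}\label{eq:chaoslb}
f_N(t)\ge\xi(q_k)+\frac{\xi''(q_1)}2\,\E\varrho_k^2-o(1).
\end{equation}
Letting $k\to\infty$ gives $\liminf_Nf_N(t)\ge\xi(q(t))$ for every $t$. Together with \eqref{eq:vint} and $\int_0^1f_N\to v$, this implies that $f_N$ converges to $\xi(q(\cdot))$ in $L^1[0,1]$. The $f_N$ are monotone and the limit is continuous, so the convergence holds at every $t\in(0,1)$.

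Returning to \eqref{eq:chaoslb}, we get $\limsup_N\E\varrho_k^2\le C(q(t)-q_k)$. Since $R_t-q_k-\varrho_k\to0$, the lemma follows on letting $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Write $\|A\|^2=\E\|A\|_N^2$, with inner product $(\cdot,\cdot)$. Let $P_tA(G)=\E[A(G^t)\mid G]$. The operator $P_t$ is self-adjoint, and $P_t^2=P_{t^2}$. Set $M=\langle\sigma^{\otimes r}\rangle$, so that $\|M\|\le1$. Then
\begin{align*}
\gain(A)&=2(A,M)-\|A\|^2=2(A,P_tM)-\|A\|^2+2(A-P_tA,M)\\
&\le\|P_tM\|^2+2\|A-P_tA\| .
\end{align*}
By Lemma~\ref{lem:chaos}, $\|P_tM\|^2=\E R_{t^2}^r$ converges to $q(t^2)^r\le q_*^r$. By Jensen's inequality, $\|A-P_tA\|\le\|A(G)-A(G^t)\|$. For a stable estimator, let $N\to\infty$ and then $t\uparrow1$ to obtain the upper bound.

The stability of $(m^k)^{\otimes r}$ is Lemma~\ref{lem:stable} in the Appendix. The last assertion follows from Theorem~\ref{thm:root}, since $q_k\uparrow q_*$.
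\end{proof}

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{equation}{0}\setcounter{lemma}{0}
We prove Lemmas~\ref{lem:phi} and~\ref{lem:guerra}, and then check that Algorithm~\ref{alg} is stable.

\subsection*{Proof of Lemma~\ref{lem:phi}}
Let $D(q)=\int_q^1\xi''(s)(\Gamma(s)-s)\,ds$. Let $\nu$ be the measure on $[0,1)$ with distribution function $\zeta_*$. If $\beta<\infty$, add an atom at $1$ so that $\nu$ has total mass $\beta$. By Fubini's theorem,
\[
\int_0^1\xi''(s)\zeta_*(s)(\Gamma(s)-s)\,ds=\int D\,d\nu .
\]
The derivative \eqref{eq:variation} is non-negative for every $\zeta\in\cU_\beta$. If $\beta<\infty$, the choice $\zeta=\beta\one_{[q,1)}$ gives $\beta D(q)\ge\int D\,d\nu$ for all $q\in[0,1]$. So $\nu$ is carried by the minimizers of $D$. If $\beta=\infty$, the choices $\zeta=\zeta_*+\one_{[q,1)}$ and $\zeta=0$ give $D\ge0$ and $\int D\,d\nu\le0$. So $D$ vanishes on the support of $\nu$, as well as at $1$. In both cases,
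\begin{equation}\label{eq:Dmin}
D(q_*)=\min_{[0,1]}D=\frac1\beta\int D\,d\nu .
\end{equation}

\noindent\textbf{Part (i):} The function $\Phi(0,\cdot)$ is even and strictly convex, and $h\ne0$. Hence $\Gamma(0)=\partial_x\Phi(0,h)^2>0$. Thus $D$ is strictly decreasing near $0$, and \eqref{eq:Dmin} forces $q_*>0$.

On $[0,q_*)$, equation \eqref{eq:pde} is a backward heat equation, and $X_s$ has law $\mathcal N(h,\xi'(s))$. This gives the formulas for $\Phi(s,\cdot)$ and $\Gamma(s)$. Let $a_n$ be the coefficients of $x\mapsto u(\tau_*,h+\sqrt{\tau_*}\,x)$ in the orthonormal Hermite basis. Then $\varphi(\tau)=\sum_na_n^2(\tau/\tau_*)^n$. The function $u(\tau_*,\cdot)$ is bounded and not constant, so it is not affine. Hence $a_n\ne0$ for some $n\ge2$. Also $\varphi(0)=\Gamma(0)>0$.

\smallskip\noindent\textbf{Part (ii):} If $q_*<1$, then $q_*$ is an interior minimum of $D$. So $\varphi(\tau_*)=\Gamma(q_*)=q_*$. If $q_*=1$, then $D(q)\ge D(1)=0$ for $q$ near $1$, which forces $\varphi(\tau_*)\ge1$. Since $\varphi\le1$, we again have $\varphi(\tau_*)=q_*$.

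By part (i), $\varphi\circ\xi'$ is strictly convex on $[0,q_*]$. Suppose $\Gamma(s_0)\le s_0$ for some $s_0<q_*$. Then $\Gamma(s)<s$ on $(s_0,q_*)$, so $D(s_0)<D(q_*)$. This contradicts \eqref{eq:Dmin}.

\smallskip\noindent\textbf{Part (iii):} Apply \eqref{eq:variation} with $\zeta=\zeta_{\omega_0}$, where $\omega_0=\min(1,\beta)$. By \eqref{eq:Dmin}, the right derivative of $\omega\mapsto\cP(\zeta_\omega)$ at $0$ is
\[
\frac12\Big(D(0)-\frac1\beta\int D\,d\nu\Big)=\frac12\big(D(0)-D(q_*)\big)=\frac v2 .
\]
\qed

\subsection*{Proof of Lemma~\ref{lem:guerra}}
We use two standard tools.

The first is the recursion for Ruelle probability cascades~\cite[Section 2.3]{Pan13}. Let $(\pi_\alpha)_{\alpha\in\mathbb N^L}$ be the cascade with parameters $0<\mu_1<\dots<\mu_L<1$. Attach independent marks to the vertices of the tree, identically distributed within each level. Let $X_L(\alpha)$ be a function of the marks along the path to $\alpha$, with $\E e^{X_L}<\infty$. Then $\E\log\sum_\alpha\pi_\alpha e^{X_L(\alpha)}=X_0$, where $X_{l-1}=\mu_l^{-1}\log\E_le^{\mu_lX_l}$ and $\E_l$ averages over the mark at level $l$.

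The second is Talagrand's positivity principle, in the form of~\cite[Theorem 1]{Pan07}. For each $\varepsilon'>0$ there is $\Lambda<\infty$, independent of $N$, with the following property. There is a random field $p$ on $\Sigma_N$ which, given some auxiliary random variables, is centered Gaussian with variance at most $\Lambda$. For every probability measure $\nu$ on $\Sigma_N$, the tilted measure $\nu_p\propto e^p\nu$ satisfies
\[
\E\,\nu_p^{\otimes2}\big(R(\sigma,\sigma')\le-\varepsilon'\big)\le\varepsilon' .
\]

\noindent\textbf{Reductions:} In case (ii), set $s_0=0$, $S=\Sigma_N$ and $y=h\one$. By the continuity in Lemma~\ref{lem:known}(ii), we may assume that $\zeta$ is a step function with values below $\beta$. If $\beta=\infty$, we then replace $\beta$ by a large finite $\beta'>\max\zeta$. This can only increase $\sF$, and it changes $\Phi_\zeta$ by at most $(\log2)/\beta'$. So we may assume that $\beta<\infty$ and
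\[
\zeta=\beta\mu_l\ \text{ on }[r_{l-1},r_l),\qquad s_0=r_0\le r_1\le\dots\le r_L=1,\qquad0<\mu_1<\dots<\mu_L<1 .
\]
In case (ii) we arrange that $\beta\mu_1=\omega$, taking $r_1=0$ if necessary.

\smallskip\noindent\textbf{Interpolation:} Let $\alpha\wedge\alpha'$ be the length of the common prefix of $\alpha$ and $\alpha'$, and write $r=r_{\alpha\wedge\alpha'}$. Let $U_1,\dots,U_N,V$ be independent centered Gaussian fields on $\mathbb N^L$. Each $U_i$ has covariance $\xi'(r)-\xi'(s_0)$, and $V$ has covariance $\theta(r)-\theta(s_0)$. In case (i), put $K(\sigma,\alpha)=K(\sigma)$. In case (ii), put $K(\sigma,\alpha)=H^{(\alpha_1)}(\sigma)$, where $H^{(1)},H^{(2)},\dots$ are independent copies of $H$. For $\lambda\in[0,1]$, define
\begin{align*}
E_\lambda(\sigma,\alpha)&=\sqrt\lambda\,\big(K(\sigma,\alpha)+\sqrt N\,V(\alpha)\big)+\sqrt{1-\lambda}\;U(\alpha)\cdot\sigma+y\cdot\sigma,\\
\psi(\lambda)&=\frac1\beta\,\E\log\sum_{\sigma\in S}\sum_\alpha\pi_\alpha e^{\beta E_\lambda(\sigma,\alpha)} .
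\end{align*}
At $\lambda=0$, enlarge $S$ to $\Sigma_N$. The cascade recursion is then the Cole--Hopf solution of \eqref{eq:pde}, and so
\[
\psi(0)\le\sum_{i=1}^N\Phi_\zeta(s_0,y_i).
\]
At $\lambda=1$, the recursion splits over the independent terms $K$ and $V$. Since $\theta'(s)=s\xi''(s)$,
\[
\psi(1)=Q+\frac N2\int_0^1s\xi''(s)\zeta(s)\,ds .
\]
Here $Q=\E\,\sF(S;K(\sigma)+y\cdot\sigma)$ in case (i), and $Q=\omega^{-1}\log\E e^{\omega F_N}$ in case (ii). It remains to bound $\psi(1)-\psi(0)$.

Let $\tilde\psi$ be defined like $\psi$, with an independent copy of $p(\sigma)$ added to the exponent. Jensen's inequality gives $0\le\tilde\psi-\psi\le\Lambda/(2\beta)$. By Gaussian integration by parts,
\[
\tilde\psi'(\lambda)=\frac{\beta N}2\,\E\big\langle J\big((\sigma,\alpha),(\sigma,\alpha)\big)-J\big((\sigma,\alpha),(\sigma',\alpha')\big)\big\rangle_\lambda .
\]
The bracket is the average over two replicas of the interpolating measure, and $NJ$ is the covariance of $K+\sqrt NV$ minus the covariance of $U\cdot\sigma$.

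Write $R=R(\sigma,\sigma')$ and $\Xi(R,r)=\xi(R)-R\xi'(r)+\theta(r)$. In case (i), $J$ is within $\delta$ of $\Xi(R,r)+c-\theta(s_0)$. In case (ii), $J=\Xi(R,r)\one\{\alpha\wedge\alpha'\ge1\}$. On the diagonal, $\Xi(1,1)=0$. The convexity of $\xi$ on $[0,1]$ gives $\Xi(R,r)\ge0$ for $R\ge0$, and hence $\Xi(R,r)\ge-C\max(-R,0)$ for all $R\in[-1,1]$.

Apply the positivity principle to the $\sigma$-marginal of the unperturbed measure, conditionally on all randomness other than $p$. It gives $\E\langle\max(-R,0)\rangle_\lambda\le2\varepsilon'$. The constant $c-\theta(s_0)$ cancels in $\tilde\psi'$, so
\[
\psi(1)-\psi(0)\le\beta N(\delta+C\varepsilon')+\frac{\Lambda}{2\beta},
\]
with $\delta=0$ in case (ii). The right side does not depend on $S$, $y$, $c$ or $K$. Choosing $\delta$ and $\varepsilon'$ small, and then $N$ large, proves both parts. \qed

\subsection*{Stability of the iterates}
\begin{lemma}\label{lem:stable}
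For all fixed $k,r\ge1$, the estimator $(m^k)^{\otimes r}$ is stable.
\end{lemma}

\begin{proof}
Let $H$ and $\widetilde H$ be the Hamiltonians of $G$ and $G^t$. Their difference is a Hamiltonian with mixture $2(1-t)\xi$. By~\cite[Lemma C.1]{BSZ}, there is a constant $C$ such that, with probability tending to one, the following bounds hold for all $\|x\|_N\le1$:
\[
\|\nabla H(x)\|_N\le C,\qquad\|\nabla^2H(x)\|_{\mathrm{op}}\le C,\qquad\|\nabla H(x)-\nabla\widetilde H(x)\|_N\le C\sqrt{1-t}.
\]
The first two also hold for $\widetilde H$. By \eqref{eq:nondeg}, with probability tending to one both runs of the algorithm satisfy $\|\Pi_{a-1}w^a\|_N\ge\frac12\sqrt{q_a-q_{a-1}}$ for all $a\le k$.

On these events, every operation in Step 2 is Lipschitz in $\|\cdot\|_N$, with a constant independent of $N$. For the non-linearity this is \eqref{eq:lip}. For the projection it follows from $\Pi_ax=x-\sum_{b\le a}R(x,e^b)e^b$. Induction on $a$ gives
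\[
\|m^k(G)-m^k(G^t)\|_N\le C_k\sqrt{1-t}.
\]
We always have $\|m^k\|_N\le1$, and $x\mapsto x^{\otimes r}$ is $r$-Lipschitz on the unit ball. The exceptional events therefore contribute $o(1)$ to the second moment, and the lemma follows.
\end{proof}

\end{document}
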